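# Countable Invariants for Kirchberg Algebras: Classification without the UCT

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Kirchberg algebras are classifiable by countable structures, with no appeal to the Universal Coefficient Theorem. The same holds, up to cocycle conjugacy, for their automorphisms and for outer amenable actions of countable groups. It follows that cocycle conjugacy in $\mathrm{Aut}(\mathcal O_2)$ has exactly the complexity of isomorphism of countable graphs. We also identify the Hausdorff quotient of $KK(A,B)$, for all separable nuclear $A$ and $B$, with the Polish group of homomorphisms between two countable modules.

## 1. Introduction

A class of objects is *classifiable by countable structures* if one can attach to each object, in a Borel manner, a countable structure whose isomorphism type is a complete invariant [14]. The model is the Kirchberg–Phillips theorem: a Kirchberg algebra which satisfies the Universal Coefficient Theorem (UCT) is determined by its $K$-theory. If the UCT is dropped, or if a group acts, the classification theorems [23, 12] take a different form. They replace isomorphism by $KK$-equivalence, which is again a relation between pairs of objects and supplies no invariant.

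Whether countable invariants exist has been unknown even for a single automorphism of the Cuntz algebra $\mathcal O_2$. Gardella and Lupini [13] proved that cocycle conjugacy in $\mathrm{Aut}(\mathcal O_2)$ is not a Borel relation, and left open whether it is classifiable by countable structures. The two neighbouring relations, conjugacy and unitary equivalence, are not [16, 20].

Our main result, Theorem 5.3, gives a positive answer for the automorphisms of every Kirchberg algebra. It also applies to the Kirchberg algebras themselves, to unital nuclear $\mathcal O_\infty$-stable algebras with the ideal property, and to outer amenable actions of countable groups on Kirchberg algebras. No UCT is assumed.

Our treatment of the Kasparov groups in §6 draws on Schochet [26]. He topologizes $KK(A,B)$ as a quotient of a separable space of $*$-homomorphisms, and proves that the product is continuous and that the Hausdorff quotient $\overline{KK}(A,B)$ is Polish. Banach's open mapping theorem then controls the index map to $\mathrm{Hom}(K_*(A),K_*(B))$. For the classification we work with spaces of *approximate* homomorphisms. These are open subsets of separable Banach spaces, so their homotopy classes form countable discrete sets. Together they make an invariant which is large enough for the index map to become a homeomorphism. For separable nuclear $A$ and $B$ the outcome is an isomorphism of topological groups
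$$\overline{KK}(A,B)\;\cong\;\mathrm{Hom}_\Lambda(G(A),G(B)),$$
where $\Lambda$ is one explicit countable category and $G(A)$ is a countable $\Lambda$-module.

In §2 we introduce systems, which allow algebras and actions to be treated together. In §3 we show that homotopic morphisms into an ultrapower are unitarily equivalent. The invariant is defined in §4, where we prove that it is complete. In §5 we show that it is Borel, deduce the main theorem, and compare it with earlier work. The Kasparov groups are treated in §6.

Besides [26], we draw on the shape theory of Effros–Kaminker [9] and Blackadar [1], and on the uniqueness techniques of Phillips [23], Szabó [27], and Gabe–Szabó [12].

A Kirchberg algebra is a separable, nuclear, simple, purely infinite $C^*$-algebra; it is either unital or stable. Ideals are closed and two-sided, and an algebra has the *ideal property* if each ideal is generated by its projections. We fix a free ultrafilter $\omega$ on $\mathbb N$ and write $A_\omega$ for the norm ultrapower. By *saturation* we mean the usual diagonal argument: countably many norm conditions on bounded unknowns in an ultrapower have an exact solution if each finite subset has approximate solutions.

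## 2. Systems and Function Spaces

In this section we describe the objects to be classified. Fix a countable group $\Gamma$ and a normal subgroup $N$, and put $Q=\Gamma/N$. A reader interested only in algebras may take $\Gamma$ to be trivial.

Recall that a Fell bundle over $\Gamma$ may be regarded as a family $(A_g)_{g\in\Gamma}$ of closed subspaces of a $C^*$-algebra with $A_gA_h\subseteq A_{gh}$ and $A_g^*=A_{g^{-1}}$. Elements of $A_g$ are *homogeneous of degree $g$*. We never add elements of different degrees.

**Definition 2.1.** A *system* $\mathcal A$ is a Fell bundle $(A_g)$ such that $A=A_e$ is unital and each fibre contains a unitary, together with unitaries $z_n\in A_n$, $n\in N$, which commute with $A$. A *morphism* $\mathcal A\to\mathcal B$ is a family of linear maps $A_g\to B_g$ preserving products, adjoints, the unit, and each $z_n$.

Morphisms are contractive. We call $\mathcal A$ separable if $A$ is separable.

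An action $\alpha$ of $\Gamma$ on $A$ gives the Fell bundle $(Au_g)$ inside the crossed product. An isomorphism from the bundle of $(A,\alpha)$ to that of $(B,\beta)$ has the form
$$au_g\longmapsto\theta(a)c_gu_g,$$
where $\theta:A\to B$ is an isomorphism, $c$ is a $\beta$-cocycle of unitary multipliers, and $\theta\alpha_g\theta^{-1}=\mathrm{Ad}\,c_g\circ\beta_g$. Thus isomorphism of the bundles is the same as cocycle conjugacy of the actions. The elements $z_n$ will be needed for actions which are not outer.

If $\mathcal B$ is a system, so are its fibrewise ultrapower $\mathcal B_\omega$ and the bundle $I\mathcal B$ with fibres $C([0,1],B_g)$. In both cases the $z_n$ are constant. Unitary equivalence of morphisms always refers to unitaries of degree $e$.

Let $\mathcal A$ be separable, and let $(a_i)$ be a sequence of homogeneous elements which is dense in each fibre. The topology of pointwise convergence on $\mathrm{Hom}(\mathcal A,\mathcal B)$ is given by the metric
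$$\mu(\varphi,\psi)=\sum_i2^{-i}\min\{1,\|\varphi(a_i)-\psi(a_i)\|\}.$$
Let $\overline{\mathrm{Hom}}(\mathcal A,\mathcal B)$ be the quotient by approximate unitary equivalence. It is metrized by $\inf_w\mu(\mathrm{Ad}\,w\circ\varphi,\psi)$.

Conjugation by a unitary in $A_g$ gives an automorphism $\alpha_g$ of $A_\omega\cap A'$ which does not depend on the unitary chosen. This is an action of $\Gamma$, and $N$ acts trivially because of the $z_n$. For finitely supported functions $\xi,\eta:Q\to A$ and a unitary $u\in A_g$, put
$$\langle\xi,\eta\rangle=\sum_q\xi(q)^*\eta(q),\qquad \|\xi\|=\|\langle\xi,\xi\rangle\|^{1/2},\qquad (u\cdot\xi)(q)=u\,\xi(g^{-1}q)\,u^*.$$

**Definition 2.2.** The system $\mathcal A$ is *admissible* if:

1. $A$ is separable and nuclear and has the ideal property;
2. there are isometries $s_{q,j}\in A_\omega\cap A'$, for $q\in Q$ and $j\in\mathbb N$, with mutually orthogonal ranges and with $\alpha_g(s_{q,j})=s_{gq,j}$;
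3. there are finitely supported $\xi_k:Q\to A$ such that $\langle\xi_k,\xi_k\rangle\to1$ and $\|u\cdot\xi_k-\xi_k\|\to0$ for every homogeneous unitary $u$.

When $\Gamma$ is trivial, (2) holds for every $\mathcal O_\infty$-stable $A$. When $Q$ is amenable, (3) holds with the normalized characteristic functions of Følner sets. For the bundle of an action, with $N$ trivial, (3) is the quasicentral approximation property, which is equivalent to amenability of the action [22]. Condition (2) is modelled on the isometric shift-absorption of [12], and the next proposition is a variant of a result found there.

**Proposition 2.3.** *Let $\mathcal A$ be a system for which $A$ is a Kirchberg algebra. Suppose that for each $g\notin N$ the unitaries of $A_g$ induce outer automorphisms of $A$. Then condition 2.2(2) holds.*

*Proof.* The algebra $F=A_\omega\cap A'$ is simple and purely infinite [17, Prop. 3.4], and an outer automorphism of $A$ induces an outer automorphism of $F$ [21, Lemma 2]. Let $g\notin N$ and let $p\in F$ be a nonzero projection. Kishimoto's lemma [18, Lemma 1.1] states that the infimum of $\|x\alpha_g(x)\|$ over positive $x\in pFp$ of norm one is zero. By saturation it is attained at some $x$. Any nonzero projection $p'\in\overline{xFx}$ then satisfies $p'\le p$ and $p'\alpha_g(p')=0$.

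Repeating this finitely often, we obtain a nonzero projection orthogonal to its translates by any given finite subset of $\Gamma\setminus N$. That projection dominates the range of an isometry. Saturation now gives an isometry $s\in F$ with $s^*\alpha_g(s)=0$ for all $g\notin N$. Choose isometries $t_j\in F$ with orthogonal ranges and put $s_{gN,j}=\alpha_g(st_j)$. ∎

**Proposition 2.4.** *Let $\mathcal A$ be separable, let $\mathcal B$ be admissible, let $\mathcal E$ be $\mathcal B$ or $I\mathcal B$, and let $\psi:\mathcal A\to\mathcal E_\omega$ be a morphism. Then there are isometries $s_{q,j}\in E_\omega$ with mutually orthogonal ranges such that*
$$\psi(u)s_{q,j}\psi(u)^*=s_{gq,j}$$
*for all $g\in\Gamma$ and all unitaries $u\in A_g$.*

*Proof.* Fix unitaries $y_g\in B_g$. The elements $\psi(u)y_g^*$ form a separable subset $Y$ of $E_\omega$. Lift each member of a dense sequence in $Y$ to a bounded sequence in $E$. The $n$-th terms of the first $n$ lifts take their values in a compact subset $Y_n$ of $B$.

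Enumerate the relations
$$s_{q,j}^*s_{q',j'}=\delta_{qq'}\delta_{jj'}1,\qquad y_gs_{q,j}y_g^*=s_{gq,j}.$$
By 2.2(2) there are contractions in $B$ which satisfy the first $n$ relations, and commute with $Y_n$, to within $1/n$. As $n$ varies, they define elements of $B_\omega\subseteq E_\omega$ which satisfy all the relations and commute with $Y$. The result follows since $\psi(u)=(\psi(u)y_g^*)y_g$. ∎

## 3. Homotopy and Unitary Equivalence

In this section we prove the uniqueness theorem on which the classification rests. Throughout, $\mathcal A$ and $\mathcal B$ are admissible and $\mathcal E$ is $\mathcal B$ or $I\mathcal B$.

Let $\varphi,\psi:\mathcal A\to\mathcal E_\omega$ be morphisms. Write $\varphi\preceq\psi$ if, for each projection $p\in A$, the ideal of $E_\omega$ generated by $\psi(p)$ contains $\varphi(p)$. This is automatic when $A$ is simple. An *intertwiner from $\varphi$ to $\psi$* is an element $v\in E_\omega$ with $v\varphi(x)=\psi(x)v$ for every homogeneous $x$.

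We use the following theorem of Gabe [11, Theorem 3.3]. Let $\varphi,\psi:A\to D$ be $*$-homomorphisms with $A$ nuclear, and suppose that $\varphi(a)$ lies in the ideal generated by $\psi(a)$ for each $a\ge0$. Then $\varphi$ is a point-norm limit of maps
$$a\longmapsto\sum_{j=1}^kc_j^*\psi(a)c_j,\qquad c_j\in D.$$

**Proposition 3.1.** *If $\varphi\preceq\psi$, then there is an infinite sequence of isometric intertwiners from $\varphi$ to $\psi$ with mutually orthogonal ranges.*

*Proof.* Take $s_{q,j}$ as in Proposition 2.4. These isometries commute with $\psi(A)$.

We begin in degree $e$. Let $a\in A$ be positive. The ideal generated by $a$ is generated by its projections, so $\varphi(a)$ lies in the ideal generated by $\psi(a)$, and Gabe's theorem applies. Given $c_1,\dots,c_k$, fix $q$ and put $w=\sum_js_{q,j}c_j$. Then
$$w^*\psi(a)w=\sum_jc_j^*\psi(a)c_j.$$
Approximation at $a=1$ bounds $\|w\|$. So saturation gives $w\in E_\omega$ with $w^*\psi(a)w=\varphi(a)$ for all $a\in A$. This $w$ is an isometry. Expanding $(\psi(a)w-w\varphi(a))^*(\psi(a)w-w\varphi(a))$ shows that $\psi(a)w=w\varphi(a)$.

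Next we average, following the method of [12]. For $q=gN$ put
$$w_q=\psi(u)w\varphi(u)^*,\qquad u\in A_g\text{ unitary}.$$
Any other choice of $g$ and $u$ replaces $u$ by $uz_na$, with $n\in N$ and $a\in A$ unitary. Since $\psi(z_n)=\varphi(z_n)=z_n$ commutes with $E_\omega$, the isometry $w_q$ is well defined. For finitely supported $\xi:Q\to A$ define
$$T_j(\xi)=\sum_qs_{q,j}\,w_q\,\varphi(\xi(q)).$$
Orthogonality of the ranges gives the first of the following identities. The second holds for every homogeneous unitary $u$, by Proposition 2.4 and the definition of $w_q$:
$$T_i(\xi)^*T_j(\eta)=\delta_{ij}\,\varphi(\langle\xi,\eta\rangle),\qquad \psi(u)T_j(\xi)\varphi(u)^*=T_j(u\cdot\xi).$$
Hence, with $\xi_k$ as in 2.2(3), the elements $T_j(\xi_k)$ are approximate solutions of
$$v_i^*v_j=\delta_{ij}1,\qquad\psi(u)v_j\varphi(u)^*=v_j.$$
Saturation gives exact solutions for a countable dense set of $u$, and hence for all $u$. Each fibre is spanned by its unitaries, so the $v_j$ are intertwiners. ∎

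**Corollary 3.2.** *Given $k$, a finite set $Y$ of homogeneous elements of $\mathcal B$, and $\delta>0$, there are isometries $r_0,\dots,r_{k-1}\in B$ with orthogonal ranges such that $\|[r_j,y]\|<\delta$ and $\|[r_j^*,y]\|<\delta$ for all $y\in Y$.*

*Proof.* Apply Proposition 3.1 with both morphisms equal to the inclusion $\mathcal B\to\mathcal B_\omega$. A finite family of isometries with orthogonal ranges in $B_\omega$ lifts to a sequence of such families in $B$. ∎

For $\psi:\mathcal A\to\mathcal B_\omega$ let $C_\psi\subseteq B_\omega$ be the $C^*$-algebra of intertwiners from $\psi$ to itself. Its unit is properly infinite by Proposition 3.1.

**Proposition 3.3.** *Let $\varphi,\psi:\mathcal A\to\mathcal B_\omega$ be morphisms with $\psi\preceq\varphi$, and let $v$ be an isometric intertwiner from $\varphi$ to $\psi$. If $[vv^*]=[1]$ in $K_0(C_\psi)$, then $\varphi$ and $\psi$ are unitarily equivalent.*

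*Proof.* Let $y$ be an isometric intertwiner from $\psi$ to $\varphi$. Then $vy$ is an isometry in $C_\psi$ whose range lies under $vv^*$. So $vv^*$ is full and properly infinite in $C_\psi$. By Cuntz [5], two full properly infinite projections with the same $K_0$-class are Murray–von Neumann equivalent. Choose $c\in C_\psi$ with $c^*c=1$ and $cc^*=vv^*$. Then $v^*c$ is a unitary intertwiner from $\psi$ to $\varphi$. ∎

**Theorem 3.4.** *Let $\Phi:\mathcal A\to(I\mathcal B)_\omega$ be a morphism. Then its evaluations $\varphi_0,\varphi_1:\mathcal A\to\mathcal B_\omega$ at the endpoints are unitarily equivalent.*

The paths representing $\Phi$ need not be equicontinuous. We get around this by a telescoping argument of the kind used in controlled $K$-theory (cf. [28]).

*Proof.* Put $\psi=\varphi_0$ and $C=C_\psi$. We also regard $\psi$ as a morphism into $(I\mathcal B)_\omega$, using constant paths.

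If $p\in A$ is a projection, then $\Phi(p)$ lifts to a sequence of paths of projections. Each of these is equivalent in $C([0,1],B)$ to the constant path at its initial value. Hence $\Phi(p)$ is equivalent to $\psi(p)$, and by evaluation so is $\varphi_1(p)$. Thus $\Phi\preceq\psi$ and $\psi\preceq\varphi_1$.

Let $V$ be an isometric intertwiner from $\Phi$ to $\psi$, let $v_0,v_1$ be its evaluations, and put $p_i=v_iv_i^*\in C$. Since $v_0\in C$, we have $[p_0]=[1]$. By Proposition 3.3 it suffices to prove that $[p_0]=[p_1]$ in $K_0(C)$.

Lift $VV^*$ to paths of projections $P_n$. Let $(a_i)$ be dense in each fibre of $\mathcal A$, and lift $\psi(a_i)$ to a bounded sequence $(y_{i,n})_n$. As $VV^*$ commutes with $\psi(\mathcal A)$,
$$\lim_{n\to\omega}\ \sup_t\|[P_n(t),y_{i,n}]\|=0\qquad\text{for each }i.$$
Fix $n$. Choose $k\ge2$ and $0=t_0<\dots<t_k=1$ so that the projections $e_j=P_n(t_j)$ satisfy $\|e_{j+1}-e_j\|<1/n$. Apply Corollary 3.2 with this $k$, with $Y=\{y_{1,n},\dots,y_{n,n}\}$, and with $\delta=1/(nk)$. Define a partial isometry
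$$c_n=\sum_{j=1}^{k-1}r_{j-1}e_jr_j^*.$$
For $y\in Y$, orthogonality of the ranges gives
$$\|[c_n,y]\|\le\Big\|\sum_{j=1}^{k-1}r_{j-1}[e_j,y]r_j^*\Big\|+2k\delta\le\sup_t\|[P_n(t),y]\|+\frac2n.$$
So $(c_n)$ defines an element $c\in C$. As $n$ varies, the first and last isometries $r_0$ and $r_{k-1}$ likewise define isometries $r,r'\in C$. Now
$$r_0e_0r_0^*+c_n^*c_n=\sum_{j=0}^{k-1}r_je_jr_j^*,\qquad c_nc_n^*+r_{k-1}e_kr_{k-1}^*=\sum_{j=0}^{k-1}r_je_{j+1}r_j^*,$$
and these two projections differ in norm by less than $1/n$. Therefore
$$rp_0r^*+c^*c=cc^*+r'p_1r'^*$$
in $C$, both sums being orthogonal. It follows that $[p_0]=[p_1]$. ∎

## 4. The Invariant

In this section we define a countable invariant of separable systems and show that it classifies admissible systems and their morphisms.

Each *variable* is assigned a degree in $\Gamma$. A *polynomial* is a homogeneous noncommutative $*$-polynomial over $\mathbb Q[i]$ in the variables and the constants $1$ and $z_n$. A *condition* $R$ consists of variables $x_1,\dots,x_k$ and finitely many inequalities
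$$\|r(x_1,\dots,x_k)\|<\lambda,\qquad r\text{ a polynomial},\quad\lambda\in\mathbb Q.$$
Let $S$ be a condition in the variables $y_1,\dots,y_l$. An *arrow* $R\to S$ is a degree-preserving substitution $y_j=x_{f(j)}$ which turns each inequality of $S$ into one of the inequalities of $R$. Conditions and arrows form a countable category $\Lambda$, which depends only on $\Gamma$ and $N$.

Let $\mathcal A$ be a separable system. If the variables of $R$ have degrees $g_1,\dots,g_k$, then the set of solutions
$$R(\mathcal A)\subseteq A_{g_1}\times\dots\times A_{g_k}$$
is open and invariant under conjugation by unitaries of $A$.

**Definition 4.1.** Two points $b,b'\in R(\mathcal A)$ are *equivalent* if $wbw^*$ is joined to $b'$ by a path in $R(\mathcal A)$ for some unitary $w\in A$. The set of equivalence classes is $M_R(\mathcal A)$.

The classes are open, so there are only countably many. An arrow $R\to S$ induces a map $M_R(\mathcal A)\to M_S(\mathcal A)$. Thus $M(\mathcal A)$ is a functor from $\Lambda$ to countable sets.

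Give the set $\mathrm{Hom}_\Lambda(M(\mathcal A),M(\mathcal B))$ of natural transformations the topology of pointwise convergence. It is closed in a countable product of countable discrete spaces, and hence Polish. A morphism $\varphi$ is contractive, so it induces a natural transformation $M(\varphi)$. This depends continuously on $\varphi$, because the classes are open, and it is unchanged by unitary conjugation. We obtain a continuous *index map*
$$\gamma:\overline{\mathrm{Hom}}(\mathcal A,\mathcal B)\longrightarrow\mathrm{Hom}_\Lambda(M(\mathcal A),M(\mathcal B)),$$
which respects composition.

Fix a sequence $a=(a_i)$ of homogeneous elements which is dense in each fibre of $\mathcal A$, and give $x_i$ the degree of $a_i$. Enumerate all inequalities satisfied by $a$. Let $R_m$ consist of the first $m$ of them, in the variables $x_1,\dots,x_{k(m)}$, where $k(m)$ is strictly increasing. Put
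$$a^{(m)}=(a_1,\dots,a_{k(m)})\in R_m(\mathcal A).$$
Truncation gives arrows $R_{m'}\to R_m$ for $m'\ge m$.

**Proposition 4.2.** *Let $\mathcal E$ be a system.*

1. *If $b=(b_i)$ is a sequence in $\mathcal E$ of the same degrees as $a$, and $\|r(b)\|\le\|r(a)\|$ for every polynomial $r$, then $a_i\mapsto b_i$ extends to a morphism $\mathcal A\to\mathcal E$.*
2. *If $b^{(m)}\in R_m(\mathcal E)$ for all large $m$, then $a_i\mapsto(b_i^{(m)})_m$ extends to a morphism $\mathcal A\to\mathcal E_\omega$.*

*Proof.* In (1), the map $r(a)\mapsto r(b)$ is well defined, contractive, and preserves the operations and constants. It extends by continuity. In (2), each inequality satisfied by $a$ is eventually satisfied by $b^{(m)}$. So $\limsup_m\|r(b^{(m)})\|\le\|r(a)\|$ for every $r$, and (1) applies in $\mathcal E_\omega$. ∎

For the rest of the section $\mathcal A$ and $\mathcal B$ are admissible.

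**Proposition 4.3.** *Let $l\in\mathbb N$ and $\varepsilon>0$. There is $m\ge l$ such that, whenever $b,b'\in R_m(\mathcal B)$ are equivalent, some unitary $w\in B$ satisfies*
$$\|wb_iw^*-b_i'\|<\varepsilon\qquad(i\le l).$$

*Proof.* Otherwise there is a counterexample $b^{(m)},b'^{(m)}$ for each $m\ge l$. After conjugating $b^{(m)}$, we may assume that the two are joined by a path in $R_m(\mathcal B)$. By compactness of $[0,1]$ this path is a point of $R_m(I\mathcal B)$. The paths define a morphism $\mathcal A\to(I\mathcal B)_\omega$ by Proposition 4.2, and its endpoints are unitarily equivalent by Theorem 3.4. Lift the implementing unitary to a sequence of unitaries $w_m\in B$. Then
$$\lim_{m\to\omega}\|w_mb_i^{(m)}w_m^*-b_i'^{(m)}\|=0\qquad(i\le l),$$
which is a contradiction. ∎

By truncation, every larger $m$ has the same property.

**Theorem 4.4.** *The index map $\gamma$ is a homeomorphism.*

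*Proof.* Given $l$ and $\varepsilon$, take $m$ from Proposition 4.3. If $M(\varphi)$ and $M(\psi)$ agree on the single element $[a^{(m)}]$, then a unitary conjugate of $\varphi$ agrees with $\psi$ to within $\varepsilon$ on $a_1,\dots,a_l$. So $\gamma$ is injective, and its inverse is continuous on its image.

To prove surjectivity, let $\eta:M(\mathcal A)\to M(\mathcal B)$ be natural. Choose $m_1<m_2<\cdots$ so that $m_j$ satisfies Proposition 4.3 for $l=j$ and $\varepsilon=2^{-j}$. Let $b^{(j)}\in R_{m_j}(\mathcal B)$ represent $\eta[a^{(m_j)}]$. By naturality the truncation of $b^{(j+1)}$ is equivalent to $b^{(j)}$. Replacing $b^{(2)},b^{(3)},\dots$ successively by unitary conjugates, we may arrange that
$$\|b_i^{(j+1)}-b_i^{(j)}\|<2^{-j}\qquad(i\le j).$$
The limits $b_i=\lim_jb_i^{(j)}$ exist and satisfy $\|r(b)\|\le\|r(a)\|$ for every $r$. Hence there is a morphism $\varphi$ with $\varphi(a_i)=b_i$.

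It remains to check that $M(\varphi)=\eta$. Each class in $M_S(\mathcal A)$ is open, so it has a representative $c=(a_{i_1},\dots,a_{i_l})$. For large $j$, selecting these coordinates is an arrow $R_{m_j}\to S$, and therefore
$$\eta[c]=\big[(b^{(j)}_{i_1},\dots,b^{(j)}_{i_l})\big].$$
These tuples converge to $\varphi(c)\in S(\mathcal B)$, whose class is open. Thus $\eta[c]=[\varphi(c)]$. ∎

**Theorem 4.5.** *Every isomorphism $M(\mathcal A)\to M(\mathcal B)$ is induced by an isomorphism $\mathcal A\to\mathcal B$. Moreover,*
$$\mathrm{Aut}(\mathcal A)/\overline{\mathrm{Inn}}(\mathcal A)\;\cong\;\mathrm{Aut}_\Lambda(M(\mathcal A))$$
*as topological groups, where $\mathrm{Inn}(\mathcal A)$ consists of the conjugations by unitaries of $A$.*

*Proof.* Lift the given isomorphism and its inverse to morphisms $\varphi$ and $\psi$. By Theorem 4.4, both composites are approximately unitarily equivalent to the identity.

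We apply Elliott's intertwining argument. Choose inductively unitary conjugates $\varphi_n,\psi_n$ of $\varphi,\psi$, and increasing finite sets $X_n\subseteq\mathcal A$, $Y_n\subseteq\mathcal B$ with fibrewise dense unions, such that $\varphi_n(X_n)\subseteq Y_n$, $\psi_n(Y_n)\subseteq X_{n+1}$, and
$$\|\psi_n\varphi_n(x)-x\|<2^{-n}\quad(x\in X_n),\qquad\|\varphi_{n+1}\psi_n(y)-y\|<2^{-n}\quad(y\in Y_n).$$
Then $\|\varphi_{n+1}(x)-\varphi_n(x)\|<2^{1-n}$ on $X_n$, and similarly for $\psi_n$. The two sequences converge pointwise to mutually inverse morphisms. The limit of $(\varphi_n)$ induces $M(\varphi)$, by continuity of $\gamma$.

In particular, $\mathrm{Aut}(\mathcal A)\to\mathrm{Aut}_\Lambda(M(\mathcal A))$ is a continuous surjection of Polish groups. Its kernel is $\overline{\mathrm{Inn}}(\mathcal A)$ by Theorem 4.4, and it is open by the open mapping theorem. ∎

## 5. Borel Families and Countable Structures

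In this section we show that $M$ can be computed in a Borel manner, and then we prove the main theorem.

Let $X$ be a standard Borel space. A *Borel family of systems* assigns to each $t\in X$ a system $\mathcal A^t$ and a fibrewise dense sequence $(a_i^t)$, of degrees independent of $t$, so that $t\mapsto\|r(a^t)\|$ is Borel for every polynomial $r$. A *Borel family of actions* $(A^t,\alpha^t)$ is defined in the same way, using $*$-polynomials in the elements $\alpha_g^t(a_i^t)$. This covers the standard parametrizations of separable $C^*$-algebras [10] and the Polish space of actions on a fixed algebra.

We regard $M(\mathcal A)$ as a structure with universe $\bigsqcup_RM_R(\mathcal A)$, a unary predicate for each condition, and a binary relation for the graph of each arrow. Isomorphisms of these structures are exactly the natural isomorphisms.

**Proposition 5.1.** *For every Borel family of systems there is a Borel map assigning to $t$ a structure on $\mathbb N$ isomorphic to $M(\mathcal A^t)$.*

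*Proof.* Let $D$ be the countable set of pairs $(R,\mathbf i)$, where $\mathbf i$ is a tuple of indices whose degrees match the variables of $R$. Let $D^t$ consist of the pairs with $a^t_{\mathbf i}\in R(\mathcal A^t)$. Membership in $D^t$ is a Borel condition on $t$, and every element of $M(\mathcal A^t)$ has a representative in $D^t$.

For each $a=a_j^t$ of degree $e$ with $\|a^*a-1\|<1/2$ and $\|aa^*-1\|<1/2$, form the unitary $a(a^*a)^{-1/2}$. These unitaries, together with $1$, make up a dense subset $W^t$ of the unitary group. By the binomial series, norms of polynomials in them and in the $a_i^t$ are Borel functions of $t$.

Call two pairs $(R,\mathbf i),(R,\mathbf i')\in D^t$ *linked* if, for some $w\in W^t$, the segment from $wa^t_{\mathbf i}w^*$ to $a^t_{\mathbf i'}$ lies in $R(\mathcal A^t)$. This is a Borel condition. Indeed, by compactness, an inequality $\|r\|<\lambda$ holds along a segment exactly when the supremum of $\|r\|$ over its rational points is less than $\lambda$.

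Linked pairs represent the same class. Conversely, suppose that two pairs represent the same class. Since $R(\mathcal A^t)$ is open, the unitary in Definition 4.1 may be taken from $W^t$, and the path may be taken to be polygonal with its intermediate vertices among the $a^t_{\mathbf j}$. So equality in $M(\mathcal A^t)$ is the equivalence relation generated by links, and it is Borel in $t$.

Enumerate $D$ and keep the first member of each class. The resulting subset of $\mathbb N$ is infinite, because infinitely many conditions have no inequalities. List it in increasing order. The predicates and relations so obtained on $\mathbb N$ depend on $t$ in a Borel manner. ∎

Stable algebras are reduced to unital ones by passing to a corner.

**Proposition 5.2.** *Let $\alpha$ be an action of $\Gamma$ on a stable Kirchberg algebra $A$, with Fell bundle $\mathcal A$. Let $p\in A$ be a nonzero projection with $[p]=0$ in $K_0(A)$.*

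1. *Each fibre of $p\mathcal Ap$ contains a unitary, and the isomorphism classes of $\mathcal A$ and $p\mathcal Ap$ determine each other.*
2. *If $\alpha_g$ is outer, then the unitaries of degree $g$ in $p\mathcal Ap$ induce outer automorphisms of $pAp$.*
3. *If $\alpha$ is amenable, then $p\mathcal Ap$ satisfies 2.2(3) with $N$ trivial.*
4. *In a Borel family of such actions, $p$ may be chosen so that the corners form a Borel family.*

*Proof.* Any two projections of this kind are equivalent [5]. So the corner is independent of $p$ up to isomorphism, and there are $t_g\in A$ with $t_g^*t_g=\alpha_g(p)$ and $t_gt_g^*=p$. Then $t_gu_g$ is a unitary of degree $g$ in the corner. As $A$ is stable and $p$ is full, there are $e_j\in A$ with $e_j^*e_j=p$ and $\sum e_je_j^*=1$ strictly. These identify $\mathcal A$ with $p\mathcal Ap\otimes\mathcal K$, which proves (1). It also proves (2), since a unitary of degree $g$ commuting with $pAp$ gives a unitary multiplier of degree $g$ commuting with $A$.

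For (3), amenability means [22] that there are finitely supported $\xi_k:\Gamma\to A$ of norm at most one such that, for all $a\in A$ and $g\in\Gamma$,
$$\langle\xi_k,\xi_k\rangle a\to a,\qquad\|a\xi_k-\xi_ka\|\to0,\qquad\|(u_g\cdot\xi_k-\xi_k)a\|\to0.$$
Put $\xi_k'=p\xi_kp$. Then $\langle\xi'_k,\xi'_k\rangle\to p$. Every unitary of degree $g$ in the corner has the form $t_gu_g$ for some $t_g$ as above. Up to errors tending to zero,
$$(t_gu_g)\cdot\xi_k'=t_g(u_g\cdot\xi_k)t_g^*\approx t_g\xi_kt_g^*\approx\xi_kp\approx\xi_k'.$$

For (4), consider contractions $e=e^*,s_1,s_2$ with $\|e\|>1/2$ which satisfy
$$e^2=e,\qquad s_i^*s_j=\delta_{ij}e,\qquad s_1s_1^*+s_2s_2^*=e$$
to within a sufficiently small universal constant. The spectral projection $p$ of $e$ near $1$ is then nonzero and equivalent to $p\oplus p$. Take the first such triple among the rational $*$-polynomials in the $a_i^t$. This is a Borel choice, and $p$ is a limit of fixed polynomials in $e$. So the elements $pa_i^tu_gp$ define a Borel family. ∎

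We are now ready for the main result. In parts (1) and (2), the assertion applies to any Borel family of the objects named.

**Theorem 5.3.** *Each of the following relations is classifiable by countable structures:*

1. *isomorphism of Kirchberg algebras, and isomorphism of unital separable nuclear $\mathcal O_\infty$-stable $C^*$-algebras with the ideal property;*
2. *cocycle conjugacy of pointwise outer amenable actions of a given countable group on Kirchberg algebras;*
3. *cocycle conjugacy of arbitrary actions of $\Gamma$ on a given Kirchberg algebra, where $\Gamma$ is $\mathbb Z^d$ or a finite group.*

*In particular, the automorphisms of any Kirchberg algebra are classifiable by countable structures up to cocycle conjugacy.*

*Proof.* By Theorem 4.5 and Proposition 5.1, it is enough to produce a Borel family of admissible systems for which isomorphism is the given relation. We may first partition the parameter space into countably many invariant Borel sets and use disjoint languages on the pieces. Unitality is a Borel condition [10], so we treat unital and stable algebras separately. In the stable case we replace each bundle by its corner, as in Proposition 5.2.

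For (1), take $\Gamma$ to be trivial. Kirchberg algebras are $\mathcal O_\infty$-stable [17], so all the systems in question are admissible.

For (2), take $N$ to be trivial and use the bundle of the action. Outerness gives 2.2(2) by Proposition 2.3, and amenability gives 2.2(3).

For (3), let $A$ be the given algebra and put $N=\{g:\alpha_g\text{ is inner}\}$. This normal subgroup is a cocycle conjugacy invariant, and it has only countably many possible values. The unitary multipliers of $A$ form a Polish group $U$ in the strict topology, and $\mathrm{Ad}:U/\mathbb T\to\mathrm{Aut}(A)$ is a continuous injection. By the Lusin–Souslin theorem and the existence of Borel cross-sections [15, 15.1 and 12.17], the inner automorphisms form a Borel set, on which an implementing unitary may be chosen in a Borel manner.

We may therefore fix $N$ and write $\alpha_n=\mathrm{Ad}\,w_n$ for $n\in N$, with $w_n$ a Borel function of $\alpha$. The unitary $w_n^*u_n$, cut down by $p$ in the stable case, commutes with the fibre of degree $e$. That fibre is simple, so a unitary of degree $n$ with this property is unique up to a scalar. Any choice of scalars gives elements $z_n$, and the resulting system is admissible by Proposition 2.3 and amenability of $Q$. We must remove the dependence on this choice.

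Suppose that $\Gamma=\mathbb Z^d$. Fix a basis $n_1,\dots,n_k$ of $N$, choose $z_{n_i}$ as above, and set
$$z_{c_1n_1+\dots+c_kn_k}=z_{n_1}^{c_1}\cdots z_{n_k}^{c_k}.$$
An isomorphism $\theta$ between two such Fell bundles satisfies $\theta(z_{n_i})=\lambda_iz'_{n_i}$ with $\lambda_i\in\mathbb T$. Since $\mathbb T$ is divisible, there is a character $\chi$ of $\Gamma$ with $\chi(n_i)=\lambda_i^{-1}$. Multiplying $\theta$ by $\chi(g)$ in degree $g$ makes it an isomorphism of systems. Hence the systems are isomorphic exactly when the actions are cocycle conjugate.

Suppose that $\Gamma$ is finite. Then $z_n^{|\Gamma|}$ is a scalar. There are exactly $|\Gamma|^{|N|}$ choices of $(z_n)$ with $z_n^{|\Gamma|}=1$ for all $n$, and they may be listed in a Borel manner. Assign to $\alpha$ the direct sum of the corresponding systems, which is admissible. An isomorphism of Fell bundles matches these choices bijectively, and so gives an isomorphism of the direct sums. Conversely, an isomorphism of the direct sums carries simple summands to simple summands, and so gives an isomorphism of the original bundles. ∎

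**Corollary 5.4.** *Isomorphism of Kirchberg algebras and cocycle conjugacy in $\mathrm{Aut}(\mathcal O_2)$ are each Borel bireducible with isomorphism of countable graphs.*

*Proof.* Isomorphism of structures in any countable language is Borel reducible to isomorphism of graphs, so Theorem 5.3 gives the upper bounds.

The lower bounds follow from known results. Gardella and Lupini [13] assign to a countable abelian group $H$, in a Borel manner, a unital UCT Kirchberg algebra $A_H$ with $K_0=H$, $K_1=0$ and $[1]=0$. They use the automorphisms $\mathrm{id}\otimes\nu$ of $A_H\otimes\mathcal O_2\cong\mathcal O_2$, for a fixed $\nu$ of order two, to reduce isomorphism of countable $\mathbb Z[1/2]$-modules to cocycle conjugacy.

Laskowski and Ulrich [19, Theorem 1.2] prove that a countable commutative ring either has only countably many countable modules up to isomorphism, or has a module isomorphism relation to which graph isomorphism is Borel reducible. The ring $\mathbb Z[1/2]$ has uncountably many modules of rank one, so the second alternative holds. ∎

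**Remark 5.5.** Three features of Theorem 5.3 are necessary. Without $\mathcal O_\infty$-stability, part (1) fails already for simple nuclear algebras [10]. Without the ideal property it fails for the algebras $C(X)\otimes\mathcal O_2$, since compact metrizable spaces are not classifiable by countable structures [14]. Part (3) fails for conjugacy in $\mathrm{Aut}(\mathcal O_2)$ [16]. We do not treat non-discrete groups, or non-outer actions of groups other than those in (3).

The theorem does not decide whether every Kirchberg algebra satisfies the UCT. It does show that a counterexample cannot be detected by comparing the Borel complexity of isomorphism with and without the UCT, since the two are equal.

**Remark 5.6.** The use of approximate relations to define homotopy invariants goes back to shape theory [9, 1]. Dadarlat [6] related shape to asymptotic morphisms. For simple algebras with no group acting, the completeness of $M$ could also be extracted from his theorem and the Kirchberg–Phillips theorem, although we have not found this, or its Borel consequence, in the literature.

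More recently, Willett and Yu [28] expressed $\overline{KK}(A,B)$ as an inverse limit of controlled $KK$-groups. Related results for $E$-theory are due to Carrión and Schafhauser [4], Bunke and Duenzinger [2], and Carrión [3]. For classification one needs, in addition, a structure attached to each algebra separately, in one countable language for all algebras, and computed in a Borel manner. On the descriptive side, Pi, Szachniewicz and Tartarotti [24] proved that $KK$-equivalence of separable unital algebras is analytic.

The principle that homotopy implies unitary equivalence in the purely infinite setting is due to Phillips [23]. Szabó [27] proved a version for equivariant homomorphisms and outer actions of amenable groups. Theorem 3.4 allows arbitrary sequences of approximate homotopies, non-simple algebras, and an inner part $N$. The last point is what the problem of [13] requires, since the aperiodic automorphisms of $\mathcal O_2$ form a single cocycle conjugacy class [21].

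## 6. The Kasparov Groups and the Index Map

In this section $\Gamma$ is trivial. We replace $M$ by a functor with values in abelian groups and use it to compute $\overline{KK}(A,B)$ as a topological group. Under the UCT, Dadarlat and Loring [8] compute this group by total $K$-theory (see also [7]). Our coefficients are larger than theirs, but no UCT is needed.

Call a unital Kirchberg algebra *standard* if $[1]=0$ in $K_0$. We use the following facts, in which $A$ and $B$ are standard.

- **(a)** Every element of $KK(A,B)$ is the class of a unital $*$-homomorphism [23, Theorem 4.1.1].
- **(b)** Two unital $*$-homomorphisms $A\to B$ are approximately unitarily equivalent if and only if their classes in $\overline{KK}(A,B)$ agree [7, §5].
- **(c)** The group $\overline{KK}(A,B)$ is Polish, and $\varphi\mapsto[\varphi]$ is continuous [26, §§2–3 and Theorem 6.2], [7].
- **(d)** Every separable nuclear $C^*$-algebra is $KK$-equivalent to a standard one [25, Prop. 8.4.5].

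A standard algebra $B$ contains isometries $t_1,t_2$ with $t_1t_1^*+t_2t_2^*=1$. The operation
$$b\oplus b'=t_1bt_1^*+t_2b't_2^*$$
is associative, commutative, and independent of $t_1,t_2$, all up to unitary conjugation. So it makes $M_R(B)$ an abelian semigroup. Let $G_R(B)$ be its Grothendieck group, taken to be zero if $R(B)$ is empty. Then $G(B)$ is a $\Lambda$-module, that is, a functor from $\Lambda$ to abelian groups, and it is countable. The additive natural transformations form a Polish group $\mathrm{Hom}_\Lambda(G(A),G(B))$ under pointwise convergence.

**Proposition 6.1.** *If $A$ and $B$ are standard, then $\varphi\mapsto G(\varphi)$ induces a homeomorphism*
$$\overline{\mathrm{Hom}}(A,B)\longrightarrow\mathrm{Hom}_\Lambda(G(A),G(B)).$$

*Proof.* First we show that $R(B)\to G_R(B)$ is onto whenever $R(B)$ is nonempty. By (a), $B$ has a unital endomorphism $\iota$ of class $-1$. Put $\theta=\mathrm{id}\oplus\iota$. By (b), $\theta\oplus\theta$ is approximately unitarily equivalent to $\theta$. So for $b\in R(B)$ the class of $\theta(b)$ is idempotent, and hence zero in $G_R(B)$. Thus $[\iota(b)]=-[b]$, which gives surjectivity. The same argument applies to $A$. Note also that each $R_m(B)$ is nonempty, because there is a unital $*$-homomorphism $A\to B$.

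Next we show that Proposition 4.3 remains true if $b$ and $b'$ are only assumed to agree in $G_{R_m}(B)$. If not, there are counterexamples $b^{(m)},b'^{(m)}$ and points $c^{(m)}\in R_m(B)$ such that $b^{(m)}\oplus c^{(m)}$ is equivalent to $b'^{(m)}\oplus c^{(m)}$. These three sequences define unital $*$-homomorphisms $\varphi,\psi,\rho:A\to B_\omega$. As in the proof of Proposition 4.3, $\varphi\oplus\rho$ and $\psi\oplus\rho$ are unitarily equivalent. So some unitary $U\in M_2(B_\omega)$ conjugates $\mathrm{diag}(\varphi,\rho)$ to $\mathrm{diag}(\psi,\rho)$.

Since $A$ is simple, Proposition 3.1 gives isometric intertwiners $v$ from $\varphi$ to $\psi$ and $y$ from $\rho$ to $\psi$. Then
$$\mathrm{diag}(1,y)\,U\,\mathrm{diag}(v,y)^*\in M_2(C_\psi)$$
is a partial isometry from $\mathrm{diag}(vv^*,yy^*)$ to $\mathrm{diag}(1,yy^*)$. Hence $[vv^*]=[1]$ in $K_0(C_\psi)$. By Proposition 3.3, $\varphi$ and $\psi$ are unitarily equivalent, which contradicts the choice of the counterexamples.

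Thus the elements of $G_R$ are represented by points, the classes are open and unitarily invariant, and Proposition 4.3 holds for them. Apart from naturality, these are the only properties of $M$ used in the proof of Theorem 4.4. That proof therefore applies to $G$. ∎

For an arbitrary separable nuclear $A$, use (d) to fix a $KK$-equivalence with a standard algebra $A^\sharp$, and put $G(A)=G(A^\sharp)$.

**Theorem 6.2.** *For all separable nuclear $C^*$-algebras $A$ and $B$ there is an exact sequence*
$$0\longrightarrow\overline{\{0\}}\longrightarrow KK(A,B)\overset{\gamma}{\longrightarrow}\mathrm{Hom}_\Lambda(G(A),G(B))\longrightarrow0.$$
*The map $\gamma$ is continuous and open, and it carries the Kasparov product to composition. Moreover, $A$ and $B$ are $KK$-equivalent if and only if $G(A)\cong G(B)$.*

*Proof.* A $KK$-equivalence induces isomorphisms of topological groups [26, Theorem 5.1], so we may assume that $A$ and $B$ are standard. Define $\gamma[\varphi]=G(\varphi)$. By (a), (b), and Proposition 6.1, this is well defined and induces a bijection
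$$\overline\gamma:\overline{KK}(A,B)\longrightarrow\mathrm{Hom}_\Lambda(G(A),G(B)).$$
It respects composition, and it is additive because $G(\varphi\oplus\psi)=G(\varphi)+G(\psi)$.

The inverse of $\overline\gamma$ is the composite
$$\mathrm{Hom}_\Lambda(G(A),G(B))\longrightarrow\overline{\mathrm{Hom}}(A,B)\longrightarrow\overline{KK}(A,B),$$
which is continuous by Proposition 6.1 and (c). A continuous bijective homomorphism between Polish groups is a homeomorphism (cf. [26, Theorem 6.3]). Hence $\overline\gamma$ is a homeomorphism, and $\gamma$ is continuous and open.

A $KK$-equivalence gives an isomorphism $G(A)\cong G(B)$ by functoriality. Conversely, such an isomorphism and its inverse lift to unital $*$-homomorphisms whose composites are approximately inner, by Proposition 6.1. The intertwining argument of Theorem 4.5 then shows that the standard algebras are isomorphic. ∎
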